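\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introtheorem}{Theorem}

\title[Dimension-Free Planiness]
{Rich Lines and Dimension-Free Planiness in Finite Field Combinatorial Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lines which meet a small set in many points tend to lie in a common flat wherever they cross.
The usual polynomial proof of this loses a factor of the dimension, so it says nothing over a fixed finite field once the dimension is large.
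We prove a version with no such loss.
If $Y\subset\F_q^n$ has at most $s^k$ points, then each point of $Y$ carries $C^kq^{\eps k}$ flats of dimension $k$ such that every line lies in one of these flats at all but $Cs$ of its points in $Y$.
Here $C$ depends only on $\eps$.
The same holds for tangents to curves of bounded degree.
As an application, we obtain an algebraic proof of Marton's conjecture in $\F_p^n$, the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao.
\end{abstract}
\maketitle

\section{Introduction}

Since Dvir's solution of the finite field Kakeya problem \cite{dvir}, polynomials have been the main tool for studying the lines which meet a given set in many points.
A polynomial of low degree which vanishes on the set must vanish on all of these lines.
Nie and Wang \cite{nie-wang} expressed this through the finite degree Zariski closure, and used Hilbert functions to bound the size of the closure.
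For example, they showed that the lines containing at least $q/2$ points of a set $Y\subset\F_q^n$ cover at most $3^n|Y|$ points.

In this paper, we ask how these lines are arranged.
The model answer comes from the proof of the joints theorem \cite{guth-katz,kaplan-sharir-shustin,quilodran}.
If $Y\subset\F_q^k$ has at most $s^k$ points, then some nonzero polynomial of degree at most $ks$ vanishes on $Y$.
This polynomial vanishes on every line containing more than $ks$ points of $Y$, so at a point where its gradient is nonzero, all such lines lie in one hyperplane.
Following Katz, \L aba and Tao \cite{katz-laba-tao}, a conclusion of this kind is called planiness.

A line has only $q$ points, so this argument is empty as soon as $k\geq q$.
In particular, it cannot be used when the field is fixed and the dimension grows, which is the usual setting in additive combinatorics and coding theory.
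Moreover, the factor $k$ really is needed if we insist on one flat at each point.
Our main result is that it disappears if we allow a small number of flats.

\begin{introtheorem}[Dimension-Free Planiness]
For every $\eps>0$ there is a constant $C$ with the following property.
Let $k\geq1$ be an integer, let $s\geq1$, and let $Y\subset\F_q^n$ satisfy $|Y|\leq s^k$.
Then we can attach to each $y\in Y$ at most $C^kq^{\eps k}$ flats through $y$, of dimension at most $k$, so that every line $\ell$ lies in a flat attached to $y$ for all but at most $Cs$ points $y\in\ell\cap Y$.
\end{introtheorem}

The constant does not depend on $n$, $k$ or $q$, and the flats depend only on $Y$.
To see what the theorem says, fix a large $q$ and take $s$ to be a small multiple of $q$.
A point of $Y$ might lie on nearly $q^k$ half-filled lines, and their directions might span a space of enormous dimension.
The theorem says that at a typical point they nevertheless fall into about $q^{\eps k}$ flats, each of which is not much larger than $Y$.
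In this respect, every set behaves like the rational points of a variety, where the lines through a smooth point lie in the tangent space.
We prove the theorem more generally for curves of bounded degree.

Counting incidences gives a dimension-free bound on the number of rich lines in terms of their concentration in flats (Corollary \ref{rich-lines}).
Applying the theorem to the lines $a+tb$ gives

\begin{introtheorem}
Let $A,B\subset\F_q^n$ be nonempty and $Y=\{a+tb \mid a\in A,\ b\in B,\ t\in\F_q\}$.
If $|Y|\leq (q/2C)^k$, then some subspace $W$ of dimension at most $k$ satisfies
\[
|B\cap W|\geq\frac{1}{2C^kq^{\eps k}}\cdot\frac{|A||B|}{|Y|}.
\]
\end{introtheorem}

Thus all of the loss in the trivial bound $|Y|\leq q|A||B|$ is accounted for, up to a small power of $q^k$, by a subspace of about the same size as $Y$.
No assumption that $Y$ is close in size to $A$ or $B$ is needed.
The special case in which it is close is already enough to prove Marton's conjecture.

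\begin{introtheorem}[Marton's Conjecture]
Let $p$ be prime and let $A\subset\F_p^n$ be a nonempty set with $|A+A|\leq K|A|$.
Then $A$ is covered by $(2K)^{O(\log p)}$ cosets of a subspace of size at most $|A|$.
\end{introtheorem}

This conjecture was proved by Gowers, Green, Manners and Tao \cite{ggmt,ggmt-torsion} using entropy, with exponent $O(p^3)$.
Our proof is independent of theirs and includes $p=2$.
We give it in order to show the strength of the planiness theorem.
The exponent $O(\log p)$ which comes out of it has the correct order.

The closest earlier results are the joints and multijoints theorems \cite{guth-katz,zhang,tidor-yu-zhao}, and the theorems of Dvir and Gopi \cite{dvir-gopi} and of Hablicsek and Scherr \cite{hablicsek-scherr}, which find a flat containing a large part of any set with many rich lines.
As sources of planiness, these need lines whose richness grows with the dimension.
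The Sylvester--Gallai theorem of Bhattacharyya, Dvir, Saraf and Shpilka \cite{bdss} has no such restriction, but concerns sets in which a constant proportion of all pairs lie in collinear triples.

Our proof starts from the method of multiplicities of Dvir, Kopparty, Saraf and Sudan \cite{dkss}.
Requiring order of vanishing $m$ on $Y$ costs only degree $O(sm)$, so the factor $k$ is gone.
The price is that the polynomial is singular on $Y$, and its tangent cone need not be a hyperplane.
As in Zhang's paper \cite{zhang}, we compare the order at a point with the order along a line through it.
The two are usually almost equal, so the direction of the line is a point of almost full multiplicity on the tangent cone.
The new step is to show that such points lie in few subspaces.
They behave like a small ball for a norm, so at some scale they form a cone $B$ for which $B+B$ has almost the same dimension as $B$.
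Such a cone is close to a subspace, and a degree bound turns this into a count of rational points.

We do not know whether the factor $q^{\eps k}$ can be removed.
Our constant $C$ is also large, about $\exp(O(\eps^{-2}))$, so the planiness theorem has content only for large $q$.
In the proof of Marton's conjecture, we reach small fields by extending scalars.

The paper is organized as follows.

In section \ref{multiplicities}, we collect preliminaries on varieties and orders of vanishing.

In section \ref{bezout}, we bound the degree needed to cover the points where a polynomial vanishes to high order.

In section \ref{cones}, we show that the points of almost full multiplicity on a form lie in few subspaces.

In section \ref{planiness}, we prove the planiness theorem and its corollaries.

In section \ref{sumsets}, we deduce Marton's conjecture.

\section{Multiplicities}\label{multiplicities}

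In this section, we fix notation and prove three simple lemmas.
(For Hasse derivatives, see \cite[Section 2]{dkss}.)

Let $\Fbar$ be an algebraic closure of $\F_q$.
A \textbf{variety} is a Zariski closed subset of $\Fbar^n$, and its \textbf{degree} is the sum of the degrees of its irreducible components.
A \textbf{cone} is a nonempty variety closed under scalar multiplication.
The dimension of a constructible set is that of its closure.
Points of $\F_q^n$ are called \textbf{rational}.

For a nonzero polynomial $f$ and a point $y$, the \textbf{leading form} $f_y$ is the nonzero homogeneous part of $f(y+x)$ of lowest degree.
Its degree is the \textbf{order} $\ord_y f$.
We have $(fg)_y=f_yg_y$.
Writing $\partial^i$ for the Hasse derivative with multi-index $i$, we have $\ord_y\partial^if\geq\ord_yf-|i|$, and $\ord_yf>j$ exactly when $\partial^if(y)=0$ for all $|i|\leq j$.
For an irreducible variety $V$, we let $\ord_Vf$ be the minimum of $\ord_yf$ over $y\in V$.
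The minimum is attained on a dense open subset, so $\ord_V(fg)=\ord_Vf+\ord_Vg$.

Besides basic dimension theory, we use three standard facts.
\begin{enumerate}[(i)]
\item If $g_1,\dots,g_c$ are polynomials of degree at most $d$ in $c$ variables, then the sum of $\prod_i\ord_yg_i$ over their isolated common zeros $y$ is at most $d^c$ \cite[Sections 12.3 and 12.4]{fulton}.
\item The closure of the image of a variety $V$ under a linear map has degree at most $\deg V$ \cite[Lemma 2]{heintz}.
\item A variety $V$ has at most $q^{\dim V}\deg V$ rational points.
\end{enumerate}
The last follows by induction on the dimension, by slicing each component of positive dimension with the $q$ rational level sets of a nonconstant coordinate.

\begin{lemma}\label{interpolation}
Let $s\geq1$ and let $Y\subset\F_q^k$ satisfy $|Y|\leq s^k$.
Then some nonzero polynomial over $\F_q$ of degree at most $5sk$ has order at least $k$ at every point of $Y$.
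\end{lemma}
\begin{proof}
Let $d=\lceil4sk\rceil\leq5sk$.
There are $\binom{d+k}{k}>(d/k)^k\geq4^ks^k$ coefficients and only $\binom{2k-1}{k}|Y|\leq4^ks^k$ linear conditions.
\end{proof}

A \textbf{curve} of degree at most $\Lambda$ is an $n$-tuple $\gamma$ of polynomials in $\F_q[t]$ of degree at most $\Lambda$.
We let $\ord_\gamma f$ be the least $|i|$ for which $(\partial^if)\circ\gamma$ is a nonzero polynomial.
Note that $\ord_{\gamma(t)}f\geq\ord_\gamma f$ for every $t$.

\begin{lemma}\label{curve-lemma}
Let $f$ be a nonzero polynomial, let $\gamma$ be a curve of degree at most $\Lambda$, and let $\mu=\ord_\gamma f$.
\begin{enumerate}
\item We have $\sum_{t\in\F_q}(\ord_{\gamma(t)}f-\mu)\leq\Lambda\deg f$.
\item For every $t$, the form $f_{\gamma(t)}$ has order at least $\mu$ at the point $\gamma'(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose $i$ with $|i|=\mu$ and $(\partial^if)\circ\gamma\neq0$.
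This polynomial has degree at most $\Lambda\deg f$, and has a zero of order at least $\ord_{\gamma(t)}f-\mu$ at each $t$.

For (2), put $y=\gamma(t)$, $v=\gamma'(t)$ and $m=\ord_yf$, and let $|i|<\mu$.
The polynomial $(\partial^if)(y+x)$ has no terms of degree less than $m-|i|$, and its part of degree $m-|i|$ is $\partial^i(f_y)$.
Substitute $x=\gamma(t+u)-y=uv+O(u^2)$.
The result is zero, and its coefficient of $u^{m-|i|}$ is $\partial^i(f_y)(v)$.
\end{proof}

\begin{lemma}\label{norm-lemma}
Let $F$ be a nonzero form of degree $d$, and put $\delta(v)=d-\ord_vF$.
Then $\delta(\lambda v)\leq\delta(v)$ for all scalars $\lambda$, and $\delta(u+v)\leq\delta(u)+\delta(v)$.
\end{lemma}
\begin{proof}
Write $F(v+x)=\sum_jG_j(x)$, with $G_j$ homogeneous of degree $j$.
By homogeneity, $F(tv+x)=\sum_jt^{d-j}G_j(x)$.
Thus $\delta(v)$ is the degree in $t$ of $F(x+tv)$, which gives the first claim.
For the second, $F(x+t_1u+t_2v)$ has degree at most $\delta(u)$ in $t_1$ and at most $\delta(v)$ in $t_2$, and we set $t_1=t_2=t$.
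\end{proof}

\section{A Bound via B\'ezout's Theorem}\label{bezout}

The points where a polynomial has order at least $m$ form a variety, but its degree may be very large.
We show that after a slight enlargement, the degree is only exponential in the number of variables, whatever the degree of the polynomial.

The argument is modelled on the proof of Faltings' product theorem \cite{faltings} and on Helmke's bound for log canonical centers \cite{helmke}.
The factor $c!$ in \eqref{center-degree} below is essential for us.
Without it, the bound would be of the form $n^n$.

\begin{theorem}\label{degree-bound}
Let $f$ be a nonzero polynomial in $n$ variables of degree $d\geq1$, let $M$ be a positive integer, and let $m$ be real.
Then there is a variety $Z$ of degree at most $(17M^2)^n$ such that
\[
\{y\mid\ord_yf\geq m\}\subset Z\subset\{y\mid\ord_yf\geq m-d/M\}.
\]
\end{theorem}
\begin{proof}
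Replacing $f$ by $f^{2Mn}$ multiplies the degree and all orders by $2Mn$.
So we may assume that $d=2Mnh$ for a positive integer $h$.

Call an irreducible variety $V$ a \textbf{center} if
\[
\ord_{V'}f\leq\ord_Vf-2h(\dim V'-\dim V)
\]
for every irreducible $V'\supset V$.
Given a point $y$, choose an irreducible $V$ containing $y$ which maximizes $\ord_Vf+2h\dim V$.
Then $V$ is a center, and comparing it with $\{y\}$ gives $\ord_Vf\geq\ord_yf-2hn=\ord_yf-d/M$.
Hence the union $Z$ of the centers with $\ord_Vf\geq m-d/M$ satisfies both inclusions.
It remains to show that the degrees of all the centers sum to at most $(17M^2)^n$.

Fix integers $0\leq c\leq n$ and $0\leq a\leq2Mn$.
Let $\mathcal V$ be the set of centers $V$ of codimension $c$ with $ah\leq\ord_Vf<(a+1)h$.
We claim that
\begin{equation}\label{center-degree}
\sum_{V\in\mathcal V}\deg V\leq\frac{(d/h)^c}{c!}.
\end{equation}
We may assume that $c\geq1$ and that $\mathcal V$ is nonempty.
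Taking $V'=\Fbar^n$ in the definition of a center shows that $a\geq2c$.
For $1\leq i\leq c$, let $I_i$ be the $\Fbar$-linear span of the Hasse derivatives of $f$ of order at most $(a-2i+1)h$.
Every element of $I_i$ has order at least $(2i-1)h\geq ih$ at every point of every $V\in\mathcal V$.

Suppose that $I_i$ vanishes on an irreducible $V'$ which contains some $V\in\mathcal V$.
Then
\[
(a-2i+1)h<\ord_{V'}f<(a+1)h-2h(\dim V'-\dim V).
\]
Thus $\dim V'-\dim V<i$, so $V'$ has codimension greater than $c-i$.

We now choose $g_c\in I_c,\dots,g_1\in I_1$ in this order.
Suppose that every component of the zero set of $g_c,\dots,g_{i+1}$ which contains a member of $\mathcal V$ has codimension $c-i$.
(This is trivially true for $i=c$.)
By the previous paragraph, $I_i$ vanishes on none of these finitely many components.
Since $\Fbar$ is infinite, some $g_i\in I_i$ vanishes identically on none of them.
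Then every component of the zero set of $g_c,\dots,g_i$ which contains a member of $\mathcal V$ has codimension $c-i+1$, and the induction continues.

At the end, every $V\in\mathcal V$ is a component of the zero set of $g_1,\dots,g_c$.
In particular, $\mathcal V$ is finite.
Restrict to a general affine subspace of dimension $c$.
There the $g_i$ have at least $\sum_{V\in\mathcal V}\deg V$ isolated common zeros at which each $g_i$ has order at least $ih$.
By fact (i), $c!\,h^c\sum_{V\in\mathcal V}\deg V\leq d^c$, which is \eqref{center-degree}.

Summing over $a$ and $c$, the total degree of the centers is at most
\[
(2Mn+1)\sum_{c=0}^n\frac{(2Mn)^c}{c!}\leq(3M)^n(2M)^ne^n\leq(17M^2)^n.\qedhere
\]
\end{proof}

\section{Cones and Subspaces}\label{cones}

In this section, we pass from multiplicities to linear subspaces.
The subspace will first be found over $\Fbar$, so we need a way to bring it down to $\F_q$.
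For subspaces $T,W\subset\Fbar^n$, let
\[
\dist(T,W)=\dim T+\dim W-2\dim(T\cap W).
\]
The following lemma is in the spirit of \cite{bergman-lenstra,kazhdan-polishchuk}.

\begin{lemma}\label{descent}
Let $T\subset\Fbar^n$ be a subspace with $\dist(T,\sigma T)\leq r$ for every $\sigma\in\operatorname{Gal}(\Fbar/\F_q)$.
Then some subspace $W$ defined over $\F_q$ satisfies $\dist(T,W)\leq r$.
\end{lemma}
\begin{proof}
Let $\varphi(W)$ be the average of $\dist(T',W)$ over the finitely many conjugates $T'$ of $T$.
Since $(T'\cap W_1)+(T'\cap W_2)\subset T'\cap(W_1+W_2)$, we have
\[
\varphi(W_1\cap W_2)+\varphi(W_1+W_2)\leq\varphi(W_1)+\varphi(W_2).
\]
So the intersection of two minimizers of $\varphi$ is a minimizer, and there is a unique smallest minimizer $W$.
It is Galois invariant, hence defined over $\F_q$, and it has the same distance from every conjugate of $T$.
Thus $\dist(T,W)=\varphi(W)\leq\varphi(T)\leq r$.
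\end{proof}

We write $B/W$ for the image of a set $B$ in the quotient by a subspace $W$.
The next proof uses the entry locus from the theory of secant varieties \cite{zak}.
It does not use Terracini's lemma or generic smoothness, which can fail in positive characteristic.

\begin{proposition}\label{secant}
Let $B$ be a cone of dimension $b$ defined over $\F_q$, and suppose that $\dim(B+B)\leq b+r$.
Then there is a subspace $W$ defined over $\F_q$ with
\[
\dim W\leq b+9r\qquad\text{and}\qquad\dim(B/W)\leq10r.
\]
\end{proposition}
\begin{proof}
Let $U$ be a component of $B$ of dimension $b$.
It is a cone, since the closure of $\Fbar\cdot U$ is irreducible and lies in $B$.
Let $X$ be the closure of $U+U$.
Choose a smooth point $z$ of $X$ which lies in $U+U$, and let $T\subset\Fbar^n$ be the tangent space to $X$ at $z$, viewed as a linear subspace.
Then $\dim T=\dim X\leq b+r$.

The fibre of the addition map $U\times U\to X$ over $z$ is nonempty, so it has dimension at least $2b-\dim X\geq b-r$.
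Thus
\[
E=\{u\in U\mid z-u\in U\}
\]
has dimension at least $b-r$.
For $u\in E$, the whole line $z+tu=(z-u)+(1+t)u$ lies in $X$.
Therefore $E\subset T$.

The set $B+E$ has dimension at most $b+r$.
It maps onto $B/T$, and every fibre of this map contains a translate of $E$.
It follows that $\dim(B/T)\leq2r$.

Let $\sigma\in\operatorname{Gal}(\Fbar/\F_q)$.
Since $\sigma B=B$, we also have $\dim(B/\sigma T)\leq2r$.
As $E\subset B$, some fibre of $E\to E/\sigma T$ has dimension at least $b-3r$.
This fibre lies in a coset of $T\cap\sigma T$, so
\[
\dist(T,\sigma T)\leq2(b+r)-2(b-3r)=8r.
\]
Lemma \ref{descent} gives $W$ defined over $\F_q$ with $\dist(T,W)\leq8r$.
Then $\dim W\leq b+9r$, and $\dim(B/W)\leq\dim(B/T)+\dim((T+W)/W)\leq10r$.
\end{proof}

\begin{theorem}\label{form-theorem}
Let $k,L$ be positive integers and $M=2^{L+2}$.
Let $F$ be a nonzero form over $\F_q$ of degree $d\geq1$ in $n$ variables.
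Suppose that the variety $\{v\mid\ord_vF\geq d/2\}$ has dimension less than $k$.
Then the rational points $v$ with $\ord_vF\geq(1-1/M)d$ are covered by at most
\[
(17M^2)^nq^{10k/L}
\]
subspaces of $\F_q^n$, each of dimension at most $(1+9/L)k$.
\end{theorem}
\begin{proof}
For $0\leq j\leq L+1$, let
\[
B_j=\{v\in\Fbar^n\mid d-\ord_vF\leq2^jd/M\}.
\]
These are increasing varieties defined over $\F_q$.
By Lemma \ref{norm-lemma}, they are cones and $B_j+B_j\subset B_{j+1}$.
By hypothesis, $\dim B_{L+1}\leq k-1$.
So for some $1\leq j\leq L$, we have $\dim B_{j+1}\leq\dim B_j+(k-1)/L$.
Proposition \ref{secant} gives a subspace $W$ defined over $\F_q$ with
\[
\dim W\leq(1+9/L)(k-1)\qquad\text{and}\qquad\dim(B_j/W)\leq10k/L.
\]

By Theorem \ref{degree-bound}, there is a variety $Z$ of degree at most $(17M^2)^n$ with $B_0\subset Z\subset B_1\subset B_j$.
The quotient map by $W$ is defined over $\F_q$, so it sends rational points to rational points.
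By facts (ii) and (iii), the rational points of $Z$ lie in at most $(17M^2)^nq^{10k/L}$ cosets of $W$.
The rational points of each coset span a subspace of dimension at most $\dim W+1\leq(1+9/L)k$.
\end{proof}

\section{Planiness}\label{planiness}

To use Theorem \ref{form-theorem}, we need a polynomial whose leading forms satisfy its hypothesis.
A polynomial obtained by counting coefficients in $\F_q^n$ need not do this.
Instead, we interpolate in every $k$-dimensional projection and multiply the results.

\begin{lemma}\label{polynomial}
Let $n\geq k$ and $1\leq s<q/20$, and let $Y\subset\F_q^n$ satisfy $|Y|\leq s^k$.
Then there are an integer $m\geq1$ and a nonzero polynomial $f$ over $\F_q$ of degree at most $5sm$ such that for every $y\in Y$,
\begin{enumerate}
\item $\ord_yf\geq m$, and
\item the variety $\{v\mid\ord_vf_y\geq\frac12\deg f_y\}$ has dimension less than $k$.
\end{enumerate}
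\end{lemma}
\begin{proof}
Let $\Pi$ be the set of surjective linear maps $\F_q^n\to\F_q^k$.
For $\pi\in\Pi$, let $g_\pi$ be the polynomial given by Lemma \ref{interpolation} for the set $\pi(Y)$.
Put
\[
f=\prod_{\pi\in\Pi}g_\pi\circ\pi,\qquad m=k|\Pi|.
\]
The degree bound and (1) are clear.
The leading form $f_y$ is the product of the forms $(g_\pi)_{\pi(y)}\circ\pi$, each of degree at most $5sk$.

For (2), let $V$ be an irreducible variety of dimension at least $k$, and let $T$ be its tangent space at a smooth point.
If $\pi(T)=\Fbar^k$, then $\pi(V)$ is dense in $\Fbar^k$, so the factor of $f_y$ belonging to $\pi$ has order $0$ along $V$.

We claim that $\pi(T)\neq\Fbar^k$ for at most a proportion $2/q$ of $\Pi$.
Choose the $k$ rows of a linear map over $\F_q$ independently at random.
Given the first $i$ rows, consider the functionals on $\Fbar^n$ whose restriction to $T$ is a combination of the restrictions of those rows.
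They form a subspace of codimension at least $k-i$, so the next row is one of them with probability at most $q^{-(k-i)}$.
Hence $\pi(T)\neq\Fbar^k$ with probability at most $1/(q-1)\leq2/q$.
Discarding the maps which are not surjective only lowers this proportion.

We conclude that
\[
\ord_Vf_y\leq\frac2q|\Pi|\cdot5sk=\frac{10s}{q}m<\frac m2\leq\frac12\deg f_y.
\]
So the variety in (2) does not contain $V$.
\end{proof}

The bound in Theorem \ref{form-theorem} is exponential in the number of variables.
The next lemma lets us assume that this number is $O(k)$.

\begin{lemma}\label{projection}
Let $a,k,L$ be positive integers with $L\geq2$, and let $N=5k+(a+3)Lk$.
Let $R\subset\F_q^n$ satisfy $|R|\leq q^{ak}$.
Then there is a linear map $\rho:\F_q^n\to\F_q^N$ such that every $R'\subset R$ with $\rank\rho(R')\leq2k$ satisfies
\[
(1-1/L)\rank R'\leq\rank\rho(R').
\]
\end{lemma}
\begin{proof}
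Choose $\rho$ uniformly at random.
The images of $r\leq5k$ linearly independent vectors are independent and uniform, and each lies in the span of the earlier ones with conditional probability at most $q^{5k-N}$.
So their rank is at most $(1-1/L)r$ with probability at most $2^rq^{(5k-N)r/L}=2^rq^{-(a+3)kr}$.
Since
\[
\sum_{r\geq1}q^{akr}\cdot2^rq^{-(a+3)kr}\leq\sum_{r\geq1}4^{-r}<1,
\]
there is a $\rho$ for which this happens to no nonempty independent subset of $R$ of size at most $5k$.
If $R'$ had rank at least $5k$, its image would then have rank more than $5k/2$.
So $R'$ has rank less than $5k$, and we apply the same property to a basis chosen from $R'$.
\end{proof}

We can now prove our main result.
The statement in the introduction is the case $\Lambda=1$.

\begin{theorem}[Dimension-Free Planiness]\label{main}
For every $\eps>0$ and every integer $\Lambda\geq1$, there is a constant $C=C(\eps,\Lambda)$ with the following property.
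Let $k\geq1$ be an integer, let $s\geq1$, and let $Y\subset\F_q^n$ satisfy $|Y|\leq s^k$.
Then there are sets $S_y\subset\F_q^n$ for $y\in Y$ such that
\begin{enumerate}
\item each $S_y$ is a union of at most $C^kq^{\eps k}$ subspaces of dimension at most $k$, and
\item for every curve $\gamma$ of degree at most $\Lambda$, there are at most $Cs$ values $t\in\F_q$ with $\gamma(t)\in Y$ and $\gamma'(t)\notin S_{\gamma(t)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix an integer $L\geq\max(9,22/\eps)$, and let $M=2^{L+2}$ and $a=2\Lambda+3$.
We will have $C\geq20$ and $C\geq\Lambda$.
So we may assume that $s<q/20$, and we need only consider curves with $\gamma(t)\in Y$ for at least $\Lambda+1$ values of $t$.
Such a curve is determined by $\Lambda+1$ of the pairs $(t,\gamma(t))$, so there are at most $(q|Y|)^{\Lambda+1}$ of them.
Let $R$ be the set of all their tangent vectors $\gamma'(t)$, for $t\in\F_q$.
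Then $|R|\leq q\cdot q^{(k+1)(\Lambda+1)}\leq q^{ak}$.

Let $\rho:\F_q^n\to\F_q^N$ be given by Lemma \ref{projection}, and let $f$ and $m$ be given by Lemma \ref{polynomial} for the set $\rho(Y)$.
For $y\in Y$, apply Theorem \ref{form-theorem} to the form $f_{\rho(y)}$.
This gives at most $(17M^2)^Nq^{10k/L}$ subspaces $W\subset\F_q^N$, each of dimension at most $(1+9/L)k\leq2k$.
For each of them, the span of $R\cap\rho^{-1}(W)$ has dimension at most
\[
\frac{1+9/L}{1-1/L}\,k\leq(1+12/L)k.
\]
Let $S_y$ be the union of these spans.

A subspace of dimension $k+j$ is the union of at most $2q^j$ subspaces of dimension $k$, namely those which contain a fixed subspace of dimension $k-1$.
So $S_y$ is a union of at most $2(17M^2)^Nq^{22k/L}$ subspaces of dimension at most $k$.
As $N/k=5+(a+3)L$ depends only on $\eps$ and $\Lambda$, this proves (1).

For (2), let $\gamma$ be one of our curves and let $\mu=\ord_{\rho\circ\gamma}f$.
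By Lemma \ref{curve-lemma}(1), the inequality
\begin{equation}\label{ordinary}
\ord_{\rho(\gamma(t))}f-\mu\leq m/M
\end{equation}
fails for at most $\Lambda\cdot5sm/(m/M)=5\Lambda Ms$ values of $t$.
Suppose that it holds for $t$, and that $y=\gamma(t)\in Y$.
The form $f_{\rho(y)}$ has degree $d=\ord_{\rho(y)}f\geq m$.
By Lemma \ref{curve-lemma}(2) and \eqref{ordinary}, its order at $\rho(\gamma'(t))$ is at least $\mu\geq(1-1/M)d$.
Thus $\rho(\gamma'(t))$ lies in one of the subspaces $W$ chosen for $y$.
Since $\gamma'(t)\in R$, we get $\gamma'(t)\in S_y$, as required.
\end{proof}

We remark that the dimension $k$ is essentially best possible, as one sees by taking $Y$ to be a subspace over a large field.

We also remark that no fixed number $r$ of subspaces is enough.
Let $n=2rk$, let $Q\subset\F_q$ have $2n$ elements, and identify $\F_q^n$ with the monic polynomials of degree $n$.
Let $Y$ consist of those with $n$ distinct roots in $Q$, so that $|Y|\leq4^n=s^k$ with $s=16^r$.
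Fixing $n-1$ of the roots gives a line containing $n+1$ points of $Y$.
Each point of $Y$ is on $n$ of these lines, and their directions are independent, so $r$ subspaces of dimension $k$ miss at least half of them.
Hence some line is missed at more than $rk$ of its points, which exceeds $Cs$ when $k$ is large.

In the following two corollaries, $C=C(\eps,1)$.

\begin{corollary}[Rich Lines]\label{rich-lines}
Let $\tau>0$, and let $Y\subset\F_q^n$ be nonempty with $|Y|\leq(\tau/2C)^k$.
Let $\mathcal L$ be a set of lines, each containing at least $\tau$ points of $Y$.
Suppose that no flat of dimension at most $k$ contains more than $\kappa$ concurrent lines of $\mathcal L$.
Then
\[
\tau|\mathcal L|\leq2C^kq^{\eps k}\kappa|Y|.
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $s=\tau/2C$.
Each line of $\mathcal L$ has its direction in $S_y$ for at least $\tau/2$ of its points $y\in Y$.
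Each $y$ is counted in this way by at most $C^kq^{\eps k}\kappa$ lines.
\end{proof}

\begin{corollary}\label{sumset-corollary}
Let $A,B\subset\F_q^n$ be nonempty and $Y=\{a+tb\mid a\in A,\ b\in B,\ t\in\F_q\}$.
If $|Y|\leq(q/2C)^k$, then some subspace $W$ of dimension at most $k$ satisfies
\[
|B\cap W|\geq\frac{1}{2C^kq^{\eps k}}\cdot\frac{|A||B|}{|Y|}.
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $s=q/2C$ to the curves $a+tb$.
There are at least $q|A||B|/2$ triples $(a,b,t)$ with $b\in S_{a+tb}$.
Such a triple is determined by $t$, $y=a+tb$ and $b$, so $\sum_{y\in Y}|B\cap S_y|\geq|A||B|/2$.
Take the largest term, and then the subspace of $S_y$ containing the most points of $B$.
\end{proof}

\section{Sets of Small Doubling}\label{sumsets}

In this section, we deduce Marton's conjecture from Corollary \ref{sumset-corollary}.
Logarithms are to base $2$, and all implied constants are absolute.

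Let $A$ be a nonempty subset of a finite vector space over $\F_p$.
Its \textbf{energy} $\mathcal E(A)$ is the number of solutions of $a_1+a_2=a_3+a_4$ in $A$.
We use the following standard results, all of which can be found in \cite{tao-vu}.
If $|A+A|\leq K|A|$, then $\mathcal E(A)\geq|A|^3/K$, and the Pl\"unnecke--Ruzsa inequality gives $|iA-jA|\leq K^{i+j}|A|$ for the iterated sumsets.
By Ruzsa's covering lemma, $P=A-A$ then satisfies $P+P\subset X+P$ for some set $X$ with $|X|\leq K^5$.
Conversely, if $K\geq2$ and $\mathcal E(A)\geq|A|^3/K$, then the Balog--Szemer\'edi--Gowers theorem gives $A_0\subset A$ with $|A_0|\geq K^{-O(1)}|A|$ and $|A_0+A_0|\leq K^{O(1)}|A_0|$.

For a subspace $W$, define
\[
\nu_A(W)=\max_x|A\cap(x+W)|,\qquad\Phi_A(W)=\frac{\nu_A(W)^2}{|W|}.
\]
We will show that a subspace maximizing $\Phi_A$ has the properties we want.
The first lemma is the only place where planiness is used.

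\begin{lemma}\label{sparse}
There is a constant $C_1$ such that if $K\geq2$, $\mathcal E(A)\geq|A|^3/K$ and $|A|\geq K^{C_1\log p}$, then $\Phi_A(W)\geq|A|^{1/2}$ for some subspace $W$.
\end{lemma}
\begin{proof}
Say $A\subset\F_p^n$.
Take $A_0\subset A$ from the Balog--Szemer\'edi--Gowers theorem, and let $P=A_0-A_0$.
Then $P+P\subset X+P$ with $|X|\leq K^{O(1)}$.
Let $c(\lambda)$ be the number of translates of $P$ needed to cover the dilate $\lambda\cdot P$.
Then $c(2\lambda)\leq|X|c(\lambda)$ and $c(2\lambda+1)\leq|X|^2c(\lambda)$, so $c(\lambda)\leq|X|^{2\log p}$ for $0\leq\lambda<p$.
As in \cite{bukh}, it follows that for all $\lambda_1,\dots,\lambda_r\in\F_p$,
\begin{equation}\label{dilates}
|A_0+\lambda_1\cdot A_0+\dots+\lambda_r\cdot A_0|\leq K^{O(r\log p)}|A_0|.
\end{equation}

Let $\eps=1/100$ and $C=C(\eps,1)$, and let $q=p^r$ be the least power of $p$ with $q^\eps\geq2C$.
Then $r=O(1)$ and $q\leq K^{O(\log p)}$.
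A basis of $\F_q$ over $\F_p$ identifies $\F_q^n$ with $(\F_p^n)^r$.
Let $B\subset\F_q^n$ correspond to $A_0^r$, and let $Y$ be the union of the sets $B+t\cdot B$ for $t\in\F_q$.
Multiplication by $t$ is given by an $r\times r$ matrix over $\F_p$, so applying \eqref{dilates} in each of the $r$ coordinates gives $|Y|\leq K^{O(\log p)}|B|$.
If $C_1$ is large enough, we therefore have
\[
|Y|\leq|B|^{1.01},\qquad q\leq|B|^{0.01},\qquad|A_0|\geq|A|^{0.99}.
\]

Let $k$ be the least integer with $q^{0.99k}\geq|Y|$.
Then $|Y|\leq(q/2C)^k$ and $q^k\leq q|Y|^{1/0.99}\leq|B|^{1.04}$.
Also, $2C^kq^{\eps k}\leq q^{2\eps k}\leq|B|^{0.03}$.
Corollary \ref{sumset-corollary}, with both sets equal to $B$, gives a subspace $U\subset\F_q^n$ with $|U|\leq|B|^{1.04}$ and $|B\cap U|\geq|B|^{0.96}$.

Let $W_i\subset\F_p^n$ be the set of $i$th coordinates of those elements of $U\subset(\F_p^n)^r$ whose first $i-1$ coordinates vanish.
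The $W_i$ are subspaces, and $|U|=\prod_i|W_i|$.
Once the first $i-1$ coordinates of an element of $U$ are fixed, its $i$th coordinate lies in a single coset of $W_i$.
Thus $|B\cap U|\leq\prod_i\nu_A(W_i)$, and
\[
\prod_{i=1}^r\Phi_A(W_i)\geq\frac{|B\cap U|^2}{|U|}\geq|B|^{0.88}=|A_0|^{0.88r}.
\]
Some factor is at least $|A_0|^{0.88}\geq|A|^{1/2}$.
\end{proof}

The second lemma is the Fourier dual of the first.
The energy estimate for the large spectrum in its proof is due to Shkredov \cite{shkredov}.

\begin{lemma}\label{dense}
There is a constant $C_2$ with the following property.
Let $A$ be a nonempty subset of a finite vector space $V$ over $\F_p$.
If $K\geq2$, $\mathcal E(A)\geq|A|^3/K$ and $|V|\geq K^{C_2\log p}|A|$, then $\Phi_A(W)>\Phi_A(V)$ for some subspace $W\subset V$.
\end{lemma}
\begin{proof}
Let $\alpha=|A|/|V|$.
For a character $\chi$ of $V$, let $\widehat A(\chi)$ be its average over $A$.
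Then
\[
\sum_\chi|\widehat A(\chi)|^2=\frac1\alpha,\qquad
\sum_\chi|\widehat A(\chi)|^4=\frac{|V|\,\mathcal E(A)}{|A|^4}\geq\frac1{K\alpha}.
\]
Let $\Delta$ be the set of characters with $|\widehat A(\chi)|^2\geq1/(2K)$.
The other characters contribute at most $1/(2K\alpha)$ to the second sum, so $|\Delta|\geq1/(2K\alpha)$.

Let $g=\sum_{\chi\in\Delta}c_\chi\chi$, where $|c_\chi|=1$ and $c_\chi\widehat A(\chi)>0$.
The average of $g$ over $A$ is at least $|\Delta|/\sqrt{2K}$.
Expanding $|g|^4$ and using H\"older's inequality on $A$, we get
\[
\mathcal E(\Delta)\geq\frac1{|V|}\sum_{x\in V}|g(x)|^4\geq\frac{\alpha|\Delta|^4}{4K^2}\geq\frac{|\Delta|^3}{8K^3}.
\]
If $C_2$ is large enough, Lemma \ref{sparse} gives a subspace $U$ of the dual group with $\Phi_\Delta(U)\geq|\Delta|^{1/2}>4K^2$.

Let $W\subset V$ be the annihilator of $U$.
For any character $\chi_0$,
\[
\sum_{\chi\in\chi_0U}|\widehat A(\chi)|^2
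=\frac{|U|}{|A|^2}\sum_{\substack{a,a'\in A\\ a-a'\in W}}\chi_0(a-a')
\leq\frac{|U|\,\nu_A(W)}{|A|}.
\]
Choosing the coset $\chi_0U$ which contains the most elements of $\Delta$ gives $\nu_A(W)\geq|A|\nu_\Delta(U)/(2K|U|)$.
Since $|U||W|=|V|$, we conclude that
\[
\Phi_A(W)\geq\frac{\Phi_\Delta(U)}{4K^2}\cdot\frac{|A|^2}{|V|}>\Phi_A(V).\qedhere
\]
\end{proof}

\begin{theorem}[Marton's Conjecture]\label{marton}
Let $A\subset\F_p^n$ be a nonempty set with $|A+A|\leq K|A|$.
Then $A$ is covered by $(2K)^{O(\log p)}$ cosets of a subspace of size at most $|A|$.
\end{theorem}
\begin{proof}
Replacing $K$ by $2K$, we may assume that $K\geq2$.
Let $W$ maximize $\Phi_A$.
After translating $A$, we may assume that $A_0=A\cap W$ has size $\nu_A(W)$.
Let $\bar A=A/W$.
For any set $X$, the sum $X+A$ contains a translate of $A_0$ in each coset of $W$ meeting $X$, so
\begin{equation}\label{fibres}
|X/W|\,\nu_A(W)\leq|X+A|.
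\end{equation}
Taking $X=A$ gives $|A|\leq|\bar A||A_0|\leq K|A|$.
Both $|\bar A+\bar A||A_0|$ and $|\bar A||A_0+A_0|$ are at most $|A+A+A|\leq K^3|\bar A||A_0|$.
Hence
\[
|\bar A+\bar A|\leq K^3|\bar A|\qquad\text{and}\qquad|A_0+A_0|\leq K^3|A_0|.
\]

We first apply Lemma \ref{dense} to $A_0\subset W$.
For every subspace $W'\subset W$, we have $\Phi_{A_0}(W')\leq\Phi_A(W')\leq\Phi_A(W)=\Phi_{A_0}(W)$.
So the lemma shows that $|W|\leq K^{3C_2\log p}|A|$.

Next, suppose that $|\bar A|$ exceeds both $K^{3C_1\log p}$ and $K^{16}$.
Lemma \ref{sparse} gives a subspace $W'\supset W$ such that $\nu=\nu_{\bar A}(W'/W)$ satisfies $\nu^2|W|/|W'|\geq|\bar A|^{1/2}$.
Applying \eqref{fibres} to $\bar A$ and $W'/W$ gives $|A/W'|\,\nu\leq K^3|\bar A|$.
Thus
\[
\nu_A(W')\geq\frac{|A|}{|A/W'|}\geq\frac{\nu|A|}{K^3|\bar A|}\geq\frac{\nu|A_0|}{K^4}.
\]
It follows that $\Phi_A(W')\geq K^{-8}|\bar A|^{1/2}\Phi_A(W)>\Phi_A(W)$, a contradiction.

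So $A$ is covered by $K^{O(\log p)}$ cosets of $W$, and $|W|\leq K^{O(\log p)}|A|$.
If $|W|>|A|$, we replace $W$ by a subspace whose size lies in $(|A|/p,|A|]$.
This multiplies the number of cosets by at most $pK^{O(\log p)}=K^{O(\log p)}$.
\end{proof}

We remark that the exponent cannot be of smaller order than $\log p$.
Let $A=\{1,\dots,h\}^n$ with $h=\lfloor\sqrt p\rfloor$, so that $|A+A|\leq2^n|A|$.
A subspace of size at most $|A|$ has dimension at most $n/2$, so each of its cosets contains at most $h^{n/2}$ points of $A$.
At least $h^{n/2}$ cosets are therefore needed.

\end{document}
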